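\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Sh}{{\rm Sh}}
\newcommand{\cro}{{\rm cr}}
\newcommand{\cS}{\mathcal S}

\begin{document}

\title{Embeddings of Large Random Simplicial Complexes\\ The Critical Constant}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every $d\ge2$ we find the sharp threshold for embeddability of the random $d$-dimensional complex $Y_d(n,c/n)$ into $\R^{2d}$. This is the higher-dimensional form of the Erd\H os--R\'enyi theorem on planarity of random graphs. The threshold is the Linial--Peled constant $c_d$. Below it the complex embeds, even when it is far from collapsible. Above it every continuous map to $\R^{2d}$ makes two disjoint simplexes meet, although all subcomplexes with $o(n^d)$ top simplexes still embed. Several open questions are stated along the way.
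\end{abstract}

\section{Introduction}

Costa and Farber \cite{CF} attached to a multi-parameter random simplicial complex its \emph{critical dimension}. They showed that it governs the Betti numbers, the fundamental group and the size of minimal cycles, and they asked which complexes embed into a random one. The present paper treats the opposite embedding problem: when does a random complex embed into Euclidean space? We work on the hyperplane where the critical dimension passes from $d-1$ to $d$, in the model $Y_d(n,c/n)$ of Linial, Meshulam and Wallach \cite{LM}, \cite{MW}.

The motivation is classical. Erd\H os and R\'enyi \cite{ER} showed that the random graph $G(n,c/n)$ stops being planar at $c=1$, together with the birth of the giant component. Every $d$-complex embeds into $\R^{2d+1}$, so the analogue of planarity is embeddability into $\R^{2d}$. Wagner \cite{Wa} proved that $Y_d(n,c/n)$ is embeddable for small $c$ and is not embeddable for large $c$. Embeddings can be obtained by collapsing the complex \cite{Ho}, which is impossible beyond a constant $\gamma_d\sim\log d$, see \cite{ALLM}, \cite{AL}. In the other direction, Adiprasito's proof of the Gr\"unbaum--Kalai--Sarkaria conjecture \cite{Ad} excludes piecewise linear (PL) embeddings for $c>(d+1)(d+2)$. To our knowledge the threshold has not been determined for any $d\ge2$.

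We show that it equals the constant $c_d=d+1-o(1)$ at which, by Linial and Peled \cite{LP}, the top real homology becomes large (Theorem \ref{main}). The proof has three parts. Firstly, once a positive proportion of all possible $d$-simplexes have null-homologous boundary, any $m\gg n^{d-1/2}$ further random ones destroy embeddability (Theorem \ref{sprinkle}). This is the principal new step. Secondly, below $c_d$ there are no large $d$-cycles over any prime field (Theorem \ref{cycles}). Thirdly, a complex without such cycles embeds (Proposition \ref{embed}). It also follows that every non-embeddable subcomplex has order $n^d$ top simplexes (Corollary \ref{global}).

The second and third parts adapt known methods. The second uses random pinning as in \cite{Mo}, \cite{CEG} and the adaptive interpolation of \cite{BM}; controlling all primes through the order of the torsion goes back to \cite{HKP}. We include a proof since \cite{LP} treats real coefficients only. For $d=2$ the third part follows Kranjc's use \cite{Kr} of Freedman's theorems, and it gives a topological embedding which need not be PL.

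\section{The model}

In the multi-parameter model an $i$-simplex whose boundary is present is included with probability $p_i=n^{-\alpha_i}$. The critical dimension changes from $d-1$ to $d$ on the hyperplane $\sum_i\binom di\alpha_i=1$, see \cite{CF}. We take $p_0=\dots=p_{d-1}=1$ and $p_d=c/n$; the limiting exponent $(0,\dots,0,1)$ lies on this hyperplane. The resulting $d$-complex is denoted $Y_d(n,c/n)$.

The integer $d\ge2$ is fixed throughout. Let $\Delta_n$ be the simplex on $\{1,\dots,n\}$. We call its $d$-simplexes \emph{faces} and its $(d-1)$-simplexes \emph{ridges}, and we put $N=\binom nd$. Two faces are \emph{disjoint} if they have no common vertex. A \emph{small sphere} is the boundary of a $(d+1)$-simplex. The abbreviation a.a.s.\ means ``with probability tending to $1$ as $n\to\infty$''.

It is convenient to use a process. Uniformly random faces arrive independently at the times of a Poisson process of rate
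$$\Lambda=\frac1n\binom n{d+1}=(1-o(1))\frac N{d+1}.$$
Let $Y_t$ be the union of the $(d-1)$-skeleton of $\Delta_n$ and the faces that have arrived by time $t$. Each face lies in $Y_t$ independently with probability $1-e^{-t/n}$. Hence for $c<c'$ and large $n$ there is a coupling with
\begin{equation}\label{couple}
Y_c\subset Y_d(n,c/n)\subset Y_{c'}.
\end{equation}

We shall use the following form of the bounded differences inequality \cite{McD}. Suppose that $X$ is a function of independent indicators whose expectations sum to $V$, and that changing one indicator changes $X$ by at most $1$. Then
\begin{equation}\label{conc}
\PP(|X-\E X|\ge u)\le 2\exp\left(-\frac{u^2}{2V+2u/3}\right).
\end{equation}

\section{The critical constant and the notion of a shadow}

For $x>0$ put
$$g(x)=x(1+de^{-x})-(d+1)(1-e^{-x}),\qquad \varphi(x)=\frac{x}{(1-e^{-x})^d}.$$
Both $g'(x)$ and $\varphi'(x)$ have the sign of the increasing function $(e^x-1)/x-d$, which is negative near $0$. Since $g(0)=0$ and $g(x)\to\infty$, the function $g$ has a unique positive zero $x_d$, and $\varphi$ increases on $[x_d,\infty)$.

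\begin{definition}
The critical constant is $c_d=\varphi(x_d)$.
\end{definition}

The preceding remarks show that
\begin{equation}\label{gphi}
g(x)>0\quad\Longrightarrow\quad\varphi(x)>c_d .
\end{equation}
We quote two known results. A \emph{core} is a nonempty set of faces in which no ridge lies in exactly one face. The support of a nonzero $d$-cycle is a core.

\begin{theorem}[Linial--Peled \cite{LP}]\label{LPthm}
For $c>c_d$ there is $a>0$ such that $b_d(Y_d(n,c/n);\R)\ge aN$, a.a.s.
\end{theorem}

\begin{theorem}[Aronshtam--Linial--\L uczak--Meshulam \cite{ALLM}]\label{ALLMthm}
For every $c>0$ there is $\delta>0$ such that a.a.s.\ every core in $Y_d(n,c/n)$ with at most $\delta n^d$ faces contains a small sphere.
\end{theorem}

\begin{remark}\label{small}{\rm
Under the conclusion of Theorem \ref{ALLMthm}, a cycle with at most $\delta n^d$ faces, over any field, is a linear combination of small spheres. Indeed, one can shrink its support by subtracting a multiple of a small sphere, and repeat. Moreover, the small spheres of $Y_d(n,c/n)$ are a.a.s.\ pairwise vertex-disjoint, since the expected number of intersecting pairs is $O(1/n)$.}
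\end{remark}

The next notion is from \cite{LNPR}, except that we count the faces of $Y$ as part of its shadow.

\begin{definition}
The shadow $\Sh_F(Y)$ of $Y\subset\Delta_n$ over a field $F$ is the set of faces $\tau$ of $\Delta_n$ such that $\partial\tau=\partial x$ for some $x\in C_d(Y;F)$.
\end{definition}

\begin{lemma}\label{large}
For $c>c_d$ there is $\kappa>0$ such that $|\Sh_{\F_2}(Y_c)|\ge\kappa\binom n{d+1}$, a.a.s.
\end{lemma}

\begin{proof}
By (\ref{couple}) and Theorem \ref{LPthm} we have $b_d(Y_c;\F_2)\ge b_d(Y_c;\R)\ge aN$ a.a.s., for some $a>0$. This Betti number grows, by one, only when an arriving face lies in the current shadow. The number of such arrivals before time $c$, while the shadow has density below $\kappa$, is dominated by a Poisson variable of mean $\kappa c\Lambda\le\kappa cN$. For $\kappa=a/(2c)$ it is a.a.s.\ less than $aN$. So the density reaches $\kappa$ by time $c$.
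\end{proof}

\section{The embedding threshold}

A continuous map $f:Y\to\R^{2d}$ is an \emph{almost embedding} if disjoint faces of $Y$ have disjoint images. Every embedding is an almost embedding.

\begin{theorem}\label{main}
Let $d\ge2$ and $c>0$ be fixed, and let $Y=Y_d(n,c/n)$. Then:
\begin{enumerate}
\item If $c<c_d$, then $Y$ embeds into $\R^{2d}$, a.a.s. For $d\ge3$ the embedding can be chosen piecewise linear.
\item If $c>c_d$, then $Y$ has no almost embedding into $\R^{2d}$, a.a.s.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{global}
For every $c>0$ there is $\delta>0$ such that a.a.s.\ every subcomplex of $Y_d(n,c/n)$ with at most $\delta n^d$ faces embeds into $\R^{2d}$. Thus for $c>c_d$ the smallest non-embeddable subcomplex has $\Theta(n^d)$ faces.
\end{corollary}

The proofs are given in \S\ref{prf}.

\begin{example}{\rm
For $d=2$ one has $c_2=2.753\ldots$ and $\gamma_2=2.455\ldots$. Between these values the random $2$-complex has a non-collapsible part with order $n^2$ triangles, and yet it embeds into $\R^4$.}
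\end{example}

{\bf Question:} \emph{Does $Y_2(n,c/n)$ admit a PL embedding into $\R^4$ for $\gamma_2<c<c_2$?} Vanishing of the van Kampen obstruction is not enough in this dimension, see \cite{FKT}.

\medskip
{\bf Question:} \emph{What is the sharp embedding threshold at the other points of the hyperplane $\sum_i\binom di\alpha_i=1$, for instance for the $d$-skeleton of a random clique complex?} Our proof uses the complete $(d-1)$-skeleton.

\section{Complexes with a large shadow}

In this section all coefficients are in $\F_2$. We write $C$ and $Z$ for the spaces of $d$-chains and $d$-cycles of $\Delta_n$.

\begin{theorem}\label{sprinkle}
Fix $\kappa,K>0$, and let $m=m(n)\le n^d$ satisfy $m/n^{d-1/2}\to\infty$. Let $Y\subset\Delta_n$ be a $d$-complex containing all ridges, in which each vertex lies in at most $Kn^{d-1}$ faces. Let $\cS$ be the set of faces of $\Sh_{\F_2}(Y)$ that are not in $Y$, and assume $|\cS|\ge\kappa\binom n{d+1}$. Add to $Y$ independent uniformly random faces $\tau_1,\dots,\tau_m\in\cS$. Then with probability $1-o(1)$, uniformly in $Y$, the resulting complex has no almost embedding into $\R^{2d}$.
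\end{theorem}

The shadow is dense, so it contains many copies of van Kampen's non-embeddable complex. The faces of such a copy can be replaced by chains of $Y$, but these chains may pass through every vertex. We shall correct them by cycles so that their incidences cancel. There is room for this because the new cycles have about $m^2$ products, whereas only $O(n^{2d-1})$ pairs of faces intersect.

We first recall the intersection numbers. Let $f:\Delta_n^{(d)}\to\R^{2d}$ be a PL map in general position. For disjoint faces let $\cro(\sigma,\tau)\in\F_2$ be the parity of the number of intersections of $f(\sigma)$ and $f(\tau)$. Extend $\cro$ linearly to the tensors in $C\otimes C$ that are supported on disjoint pairs. We need two facts.
\begin{itemize}
\item[(I)] \emph{If $T\in Z\otimes Z$ is supported on disjoint pairs, then $\cro(T)=0$.} To see this, count intersections of $f(\sigma)$ with $f(\tau)+v$ for a small generic vector $v$. This defines a bilinear form on all of $C$, which agrees with $\cro$ on disjoint pairs. It vanishes on pairs of cycles, since $\R^{2d}$ is contractible.
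\item[(II)] (Van Kampen \cite{vK}.) \emph{If $J\subset\Delta_n$ is a join of $d+1$ three-point sets, then $\sum\cro(\sigma,\tau)=1$, the sum being over unordered pairs of disjoint faces of $J$.}
\end{itemize}
For a face $\tau$ of such a $J$, let $\Sigma_\tau$ be the set of faces of $J$ disjoint from $\tau$. It is an octahedral sphere with $2^{d+1}$ faces, and we also regard it as an element of $Z$.

Next we define a product. For $x,y\in C$ let $x\cdot y$ be the tensor obtained from $x\otimes y$ by deleting all terms $\sigma\otimes\tau$ with $\sigma,\tau$ disjoint. For a subspace $S\subset Z$ let $S^2$ be the span of all $x\cdot y$ with $x,y\in S$. It is invariant under the swap of the tensor factors.

For each $\tau\in\cS$ fix a cycle $z_\tau=\tau+x_\tau$ with $x_\tau\in C_d(Y)$. Extend $\tau_1,\dots,\tau_m$ to an infinite independent sequence and put
$$S_t=\langle z_{\tau_1},\dots,z_{\tau_t}\rangle,\qquad U_t=S_t^2,\qquad G_t(\tau)=\bigl(S_t+\langle z_\tau\rangle\bigr)^2 .$$
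Let $r(t)=\E\dim U_t$ and $\Delta(t)=r(t+1)-r(t)\ge0$. For $\sigma\in\cS$ let $e_t(\sigma)=\E\dim\bigl(G_t(\sigma)/U_t\bigr)$. The average of $e_t(\sigma)$ over $\sigma\in\cS$ is $\Delta(t)$.

We say that $\tau\in\cS$ is \emph{adapted} at time $t$ to a set $\Sigma\subset\cS$ if there is one $y\in S_t$ such that
\begin{equation}\label{adapt}
z_\sigma\cdot(z_\tau+y)\in G_t(\tau)\qquad\mbox{for all }\sigma\in\Sigma .
\end{equation}

\begin{lemma}\label{exch}
Fix $\Sigma\subset\cS$. Let $\tau\in\cS$ be uniformly random and independent of the $\tau_i$. The probability that $\tau$ is not adapted to $\Sigma$ at time $t$ is at most $\frac1{t+1}\sum_{\sigma\in\Sigma}e_{t+1}(\sigma)$.
\end{lemma}

\begin{proof}
We may take $\tau=\tau_{t+1}$, so that $G_t(\tau)=U_{t+1}$. For $j\le t+1$ let $w_j$ be the vector $(z_\sigma\cdot z_{\tau_j})_{\sigma\in\Sigma}$, with each entry taken modulo $U_{t+1}$. Condition (\ref{adapt}) says that $w_{t+1}$ lies in the span of $w_1,\dots,w_t$. All $w_j$ lie in $\bigoplus_\sigma G_{t+1}(\sigma)/U_{t+1}$. The number of indices $j$ for which $w_j$ is outside the span of the others is at most the dimension of this space. As $U_{t+1}$ is symmetric in $\tau_1,\dots,\tau_{t+1}$, each index is equally likely to have this property.
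\end{proof}

For independent uniform $\sigma,\tau\in\cS$, independent also of the $\tau_i$, put
$$\mu_t=\E\dim\frac{G_t(\sigma)\cap G_t(\tau)}{U_t},\qquad \nu_t=\frac{\Delta(t+1)}{t+1}.$$

\begin{lemma}\label{time}
There is $t\le m$ with $\mu_t+\nu_t=O(n^{2d-1}/m^2)=o(1)$.
\end{lemma}

\begin{proof}
The dimension of $U_t$ is at most the number of ordered pairs of intersecting faces of $Y\cup\{\tau_1,\dots,\tau_t\}$. Every face of $\Delta_n$ meets $O(n^{d-1})$ faces of $Y$, and two independent samples meet with probability $O(1/n)$. Hence $D:=r(m+2)=O(n^{2d-1})$.

Take $\sigma=\tau_{t+1}$ and $\tau=\tau_{t+2}$. The space $U_{t+2}$ is spanned by $G_t(\sigma)+G_t(\tau)$ together with $z_\sigma\cdot z_\tau$ and its swap. If $\tau$ is adapted to $\{\sigma\}$ at time $t$, these two vectors already lie in $G_t(\sigma)+G_t(\tau)$. By Lemma \ref{exch} this fails with probability at most $\nu_t$. The dimension formula for an intersection now gives
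$$\mu_t\le 2r(t+1)-\bigl(r(t+2)-2\nu_t\bigr)-r(t)=\Delta(t)-\Delta(t+1)+2\nu_t .$$
The numbers $\Delta(0),\dots,\Delta(m+1)$ are nonnegative and sum to $D$. So some $t_0\in[m/3,2m/3]$ has $\Delta(t_0)\le4D/m$, and
$$\sum_{t=t_0}^m(\mu_t+\nu_t)\le\Delta(t_0)+3\sum_{t=t_0}^m\nu_t\le\frac{13D}{m}.$$
The sum has at least $m/3$ terms.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sprinkle}]
Fix $t$ as in Lemma \ref{time}, drop it from the notation $G_t$, and let $Y'=Y\cup\{\tau_1,\dots,\tau_t\}$. We claim that with probability $1-o(1)$ there is a join $J$ of $d+1$ three-point sets, with all faces in $\cS$, such that
\begin{itemize}
\item[(a)] no face of $J$ lies in $Y'$;
\item[(b)] every face $\tau$ of $J$ is adapted to $\Sigma_\tau$ at time $t$;
\item[(c)] $G(\sigma)\cap G(\tau)=U_t$ for all disjoint faces $\sigma,\tau$ of $J$.
\end{itemize}
Choose the $3(d+1)$ vertices of $J$ independently and uniformly. Let $\mathcal J$ be the event that they are distinct and all faces of $J$ lie in $\cS$. Applying Jensen's inequality to each of the $d+1$ parts in turn gives $\PP(\mathcal J)\ge\kappa^{3^{d+1}}-o(1)$.

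Each face of $J$ equals a given element of $\cS$ with probability at most $1/|\cS|$, and a face $\tau$ is independent of $\Sigma_\tau$. So the probability that $\mathcal J$ holds and (a), (b) or (c) fails is $O(t/|\cS|+\nu_t+\mu_t)=o(1)$; for (b) we use Lemma \ref{exch}. The event $\mathcal J$ is independent of the $\tau_i$, and the claim follows.

Fix such a $J$. For each face $\tau$ of $J$ take $y_\tau\in S_t$ from (b) and write
$$\zeta_\tau=z_\tau+y_\tau=\tau+u_\tau,\qquad u_\tau\in C_d(Y').$$
Let $\sigma,\tau$ be disjoint faces of $J$. By (\ref{adapt}), and since $y_\sigma\in S_t$,
$$\zeta_\sigma\cdot\zeta_\tau=z_\sigma\cdot\zeta_\tau+y_\sigma\cdot\zeta_\tau\in G(\tau).$$
Likewise $\zeta_\tau\cdot\zeta_\sigma\in G(\sigma)$, so $\zeta_\sigma\cdot\zeta_\tau\in G(\sigma)$ by swapping. Now (c) gives
\begin{equation}\label{inU}
\zeta_\sigma\cdot\zeta_\tau\in U_t .
\end{equation}
Elements of $U_t$ involve only faces of $Y'$, and $\sigma\notin Y'$. For a face $\xi$ meeting $\sigma$, the coefficient of $\sigma\otimes\xi$ in $\zeta_\sigma\cdot\zeta_\tau$ is the coefficient of $\xi$ in $\zeta_\tau$. Therefore \emph{every face of $\zeta_\tau$ is disjoint from $\sigma$}. The same holds with $\sigma$ and $\tau$ exchanged.

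Suppose that $Y'$ has an almost embedding. Extend it to $\Delta_n^{(d)}$ and approximate it by a PL map in general position. Then $\cro$ vanishes on all disjoint pairs of faces of $Y'$. By (\ref{inU}) there is $T_0\in S_t\otimes S_t$ such that
$$T=\zeta_\sigma\otimes\zeta_\tau+T_0=\sigma\otimes\tau+\sigma\otimes u_\tau+u_\sigma\otimes\tau+(u_\sigma\otimes u_\tau+T_0)$$
is supported on disjoint pairs. The first three terms on the right are supported on disjoint pairs. Hence the bracket is supported on disjoint pairs of faces of $Y'$, and $\cro$ vanishes on it. Fact (I), applied to $T$, yields
$$\cro(\sigma,\tau)=\cro(\sigma,u_\tau)+\cro(u_\sigma,\tau)=\cro(\zeta_\tau,\sigma)+\cro(\zeta_\sigma,\tau).$$
Summing over unordered pairs of disjoint faces of $J$ we obtain
$$\sum_{\{\sigma,\tau\}}\cro(\sigma,\tau)=\sum_{\tau}\cro(\zeta_\tau,\Sigma_\tau).$$
Each term on the right is zero by (I), since $\zeta_\tau$ and $\Sigma_\tau$ are cycles without common vertices. This contradicts (II).
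\end{proof}

{\bf Question:} \emph{For $c>c_d$, must every map $Y_d(n,c/n)\to\R^{2d}$ make a positive proportion of the pairs of disjoint faces meet?} The argument above produces only one such pair.

\section{Shadows and cycles below the critical constant}

The goal of this section is the following statement.

\begin{theorem}\label{cycles}
Let $c<c_d$. Then a.a.s., for all primes $p$ simultaneously, the space of $d$-cycles of $Y_c$ over $\F_p$ is spanned by small spheres.
\end{theorem}

We first fix a field $F$. Independently of $Y_t$, \emph{pin} each ridge with probability $1-e^{-h}$, where $h\ge0$. Let $L(t,h)\subset C_{d-1}(\Delta_n;F)$ be spanned by the pinned ridges and the boundaries of the faces of $Y_t$. For a ridge $\rho$ and a face $\tau$ put
$$R(t,h)=\frac{\E\,{\rm codim}\,L(t,h)}{N},\qquad a(t,h)=\PP(\rho\in L(t,h)),$$
$$s(t,h)=\PP(\partial\tau\in L(t,h)).$$
By symmetry these do not depend on $\rho$ or $\tau$. They are smooth in $(t,h)$, the functions $a$ and $s$ are nondecreasing in both variables, and
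\begin{equation}\label{der}
R(0,h)=e^{-h},\qquad\partial_hR=-(1-a),\qquad\partial_tR=-\frac{\Lambda}{N}(1-s).
\end{equation}

\begin{lemma}\label{pin}
Fix $\epsilon>0$. Uniformly in $t\le c_d$ and $h\ge0$,
$$s(t,h)\le a(t,h+2\epsilon)^{d+1}+o(1).$$
\end{lemma}

\begin{proof}
Put $q=1-e^{-\epsilon}$ and $\beta=a(t,h+2\epsilon)$. We obtain $L(t,h+\epsilon)$ from $L(t,h)$ by pinning each ridge afresh with probability $q$. Let $\Phi$ be the set of ridges lying in $L(t,h+\epsilon)$.

\emph{Step 1.} Call a face $\tau$ filled if $\partial\tau\in L(t,h)$. Suppose a ridge $\rho$ lies in at least $\sqrt n$ filled faces. If the other $d$ ridges of one of them are all freshly pinned, then $\rho\in\Phi$. These sets of $d$ ridges are disjoint, so $\rho\in\Phi$ with conditional probability at least $1-(1-q^d)^{\sqrt n}$. The remaining ridges lie in at most $N\sqrt n=o(n^{d+1})$ filled faces altogether. Hence
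\begin{equation}\label{step1}
s(t,h)\le\PP(\mbox{all ridges of $\tau$ lie in }\Phi)+o(1).
\end{equation}

\emph{Step 2.} Fix $\eta>0$ and a set $W$ of ridges. We claim that
\begin{equation}\label{step2}
|W\cap\Phi|\le\beta|W|+\eta N
\end{equation}
with probability $1-e^{-\Omega(N)}$. Pin each ridge of $W$ once more with probability $q$, and let $X$ be the resulting increase in $\dim L(t,h+\epsilon)$. Reveal these last pins one at a time. At each stage the current span is contained in a copy of $L(t,h+2\epsilon)$, and it is independent of the next pin. So $\E X\ge q(1-\beta)|W|$. On the other hand, $X$ is at most the number of last pins in $W\setminus\Phi$.

Inequality (\ref{conc}) applies to $X$ with $V=O(N)$, and also, given $\Phi$, to this number of pins. Thus, outside an event of probability $e^{-\Omega(N)}$,
$$q(1-\beta)|W|-q\eta N/2\le X\le q|W\setminus\Phi|+q\eta N/2 .$$
This proves (\ref{step2}).

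\emph{Step 3.} A \emph{cylinder set} is a subset of $\{1,\dots,n\}^d$ of the form $P=P_1\cap\dots\cap P_d$, where membership in $P_i$ does not depend on the $i$-th coordinate. There are at most $2^{dn^{d-1}}=e^{o(N)}$ of them. For $k\le d!$ let $W_k(P)$ be the set of ridges with at least $k$ orderings in $P$. A.a.s.\ (\ref{step2}) holds for all the sets $W_k(P)$. Summing over $k$, every cylinder set $P$ then contains at most $\beta|P|+\eta n^d$ orderings of ridges of $\Phi$.

Assume this. Choose vertices $v_0,\dots,v_d$ independently and uniformly, and let $\rho_i$ be the tuple omitting $v_i$. Let $\pi_k$ be the probability that $\rho_0,\dots,\rho_{k-1}$ are all orderings of ridges of $\Phi$. For fixed $v_k$, this condition says that $\rho_k$ lies in a certain cylinder set. Hence $\pi_{k+1}\le\beta\pi_k+\eta$, and $\pi_{d+1}\le\beta^{d+1}+(d+1)\eta$. As $\eta$ is arbitrary, the lemma follows from (\ref{step1}).
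\end{proof}

\begin{proposition}\label{field}
For every fixed field $F$ and every $c<c_d$ one has $s(c,0)\to0$.
\end{proposition}

\begin{proof}
In this proof put $b=c_d$ and
$$\Psi(\beta)=e^{-b\beta^d}+b\beta^d(1-\beta)-\frac b{d+1}(1-\beta^{d+1}),\qquad0\le\beta\le1 .$$
Then $\Psi'(\beta)=bd\beta^{d-1}(1-\beta-e^{-b\beta^d})$, which is negative at $\beta=1$. At an interior critical point, $x=b\beta^d$ satisfies $\beta=1-e^{-x}$. There $\varphi(x)=b$ and $\Psi(\beta)-\Psi(0)=g(x)/(d+1)$, which is $\le0$ by (\ref{gphi}). Therefore
$$\max\Psi=\Psi(0)=1-\frac b{d+1}.$$

Fix $\epsilon\in(0,1)$. For $u\in[0,\sqrt\epsilon]$ let $h_u:[0,b]\to[0,\infty)$ solve
$$h_u'(t)=-a(t,h_u(t)+2\epsilon)^d,\qquad h_u(b)=u .$$
Write $\beta_t=a(t,h_u(t)+2\epsilon)$ and $a_t=a(t,h_u(t))\le\beta_t$. By (\ref{der}) and Lemma \ref{pin},
$$\frac{d}{dt}R(t,h_u(t))\le-\frac{1-\beta_t^{d+1}}{d+1}+\beta_t^d(1-\beta_t)+(\beta_t-a_t)+o(1).$$
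By Jensen's inequality,
$$R(0,h_u(0))\le\exp\Bigl(-\int_0^b\beta_t^d\,dt\Bigr)\le\frac1b\int_0^be^{-b\beta_t^d}\,dt .$$
Integrating, and using $R(b,0)\le R(b,u)+u$, we get
\begin{equation}\label{interp}
R(b,0)\le\max\Psi+\sqrt\epsilon+\int_0^b(\beta_t-a_t)\,dt+o(1).
\end{equation}
Since $a$ is nondecreasing in $h$, the derivative $\partial_uh_u(t)$ is positive and nonincreasing in $t$. It equals $1$ at $t=b$, so it is at least $1$ throughout. Hence for each $t$
$$\int_0^{\sqrt\epsilon}(\beta_t-a_t)\,du\le\int_0^\infty\bigl(a(t,h+2\epsilon)-a(t,h)\bigr)\,dh\le2\epsilon .$$
Average (\ref{interp}) over $u$, let $n\to\infty$ and then $\epsilon\to0$. This gives $R(b,0)\le1-b/(d+1)+o(1)$. But (\ref{der}) shows that
$$R(b,0)=1-\frac b{d+1}+\frac1{d+1}\int_0^bs(t,0)\,dt+o(1).$$
So the integral tends to $0$, and the result follows by monotonicity in $t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cycles}]
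For a family $\mathcal F$ of fields let $s_{\mathcal F}(t)$ be the probability that a given face lies in $\Sh_F(Y_t)$ for some $F\in\mathcal F$. We begin with an observation.

\emph{If $s_{\mathcal F}(c)\to0$, then a.a.s.\ the $d$-cycles of $Y_c$ over every $F\in\mathcal F$ are spanned by small spheres.} Indeed, a face $\sigma$ in the support of an $F$-cycle of $Y_c$ lies in $\Sh_F(Y_c-\sigma)$, and $Y_c-\sigma$ is independent of the event $\sigma\in Y_c$. The expected number of such faces is therefore at most $c\Lambda s_{\mathcal F}(c)=o(n^d)$. Now apply Remark \ref{small}.

It remains to prove that $s_{\mathcal F}(c)\to0$ when $\mathcal F$ consists of all the fields $\F_p$. Fix $c<c'<c_d$. Let $\mathcal E$ be the event that the rational $d$-cycles of $Y_{c'}$ are spanned by pairwise vertex-disjoint small spheres. By Proposition \ref{field}, the observation and Remark \ref{small}, it holds a.a.s.

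Let $A$ be the number of faces that arrive before time $c'$ and lie in the current shadow over some $\F_p$. Then $\E A=\Lambda\int_0^{c'}s_{\mathcal F}(t)\,dt$. Fix $P\ge2$. By Proposition \ref{field}, the arrivals lying in the shadow over $\Q$, or over $\F_p$ with $p\le P$, contribute $o(N)$ to $\E A$. Let $A'$ count the other arrivals counted by $A$.

Consider the order $\theta_t$ of the torsion subgroup of $\Gamma_t=C_{d-1}(\Delta_n;\Z)/\partial C_d(Y_t;\Z)$. An arrival $\tau$ outside the rational shadow multiplies $\theta_t$ by the divisibility of $\partial\tau$ in $\Gamma_t/{\rm torsion}$. This factor is at least $1$, and it is at least $p$ if $\tau\in\Sh_{\F_p}$. On $\mathcal E$, an arrival inside the rational shadow is a repetition or completes a small sphere, so it leaves $\Gamma_t$ unchanged. Thus $\theta_{c'}\ge P^{A'}$ on $\mathcal E$.

Let $M$ be the total number of arrivals before time $c'$. The integer $\theta_{c'}$ divides every nonzero minor of largest order of the boundary matrix. Hadamard's inequality gives $\theta_{c'}\le(d+1)^{M/2}$. Also $\E(M\cdot1_{\mathcal E^c})=o(N)$ by Cauchy--Schwarz. Consequently
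$$\E A\le\frac{c'\Lambda\log(d+1)}{2\log P}+o(N).$$
As $P$ is arbitrary, $\int_0^{c'}s_{\mathcal F}(t)\,dt\to0$. By monotonicity $s_{\mathcal F}(c)\to0$.
\end{proof}

\section{Embeddings of complexes without large cycles}

This section is deterministic. We use Freedman's theorems \cite{Fr} that every homology $3$-sphere bounds a compact contractible topological $4$-manifold, and that a simply connected topological homology $4$-sphere is homeomorphic to $S^4$. For regular neighbourhoods and the PL $h$-cobordism theorem see \cite{RS}.

\begin{proposition}\label{embed}
Let $Y\subset\Delta_n$ be a complex of dimension at most $d$ containing all ridges. Suppose that its small spheres are pairwise vertex-disjoint and span its $d$-cycles over $\F_p$ for every prime $p$. Then $Y$ embeds into $\R^{2d}$. For $d\ge3$ the embedding can be chosen PL.
\end{proposition}

\begin{proof}
Remove one face from each small sphere to get $Y'$. Then $H_d(Y';\F_p)=0$ for all $p$. So $H_d(Y';\Z)=0$ and $H_{d-1}(Y';\Z)$ is free. As $Y'$ is $(d-2)$-connected, a basis of $H_{d-1}(Y';\Z)$ is represented by simplicial maps from triangulated $(d-1)$-spheres. Attach their simplicial mapping cones. This gives an acyclic simplicial complex $X\supset Y'$ of dimension at most $d$, which is simply connected if $d\ge3$. Let $X^+$ be the union of $X$ with the solid $(d+1)$-simplexes bounded by the small spheres of $Y$. Then $Y\subset X^+$, and $X^+$ collapses to $X$.

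Place the vertices of $X^+$ on the moment curve $x\mapsto(x,x^2,\dots,x^{2d})$ so that the $d+2$ vertices of each solid are consecutive, and extend linearly. Each solid is a face of the convex hull of all the vertices. Indeed, for its parameters $x_1,\dots,x_{d+2}$ take the polynomial $\prod_i(x-x_i)$, with one factor repeated if $d$ is odd. It has degree at most $2d$ and is positive at all other vertices. So a solid meets any other simplex only in their common face.

Any $2d+1$ vertices are affinely independent. After a small perturbation, the map is therefore injective except for finitely many transverse double points, each interior to two disjoint $d$-simplexes. Near a double point a regular neighbourhood of the image is a plumbing of the two sheets. Undoing these plumbings gives a compact PL $2d$-manifold $W$ that contains $X^+$ in its interior and collapses to it.

Thus $W$ is a regular neighbourhood of $X$. It is acyclic, so $\partial W$ is a homology sphere by Lefschetz duality. Since $X$ has codimension at least $d$ and $W\setminus X\simeq\partial W$, general position shows that $\pi_1(\partial W)\to\pi_1(W)$ is onto, and is an isomorphism if $d\ge3$.

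For $d\ge3$ the manifold $W$ is contractible, has dimension at least $6$ and has simply connected boundary. By the $h$-cobordism theorem it is a PL ball.

For $d=2$ glue to $W$ a contractible $4$-manifold bounded by $\partial W$. The result is a homology $4$-sphere. It is simply connected because $\pi_1(\partial W)\to\pi_1(W)$ is onto. Hence it is $S^4$, and its proper subset $W$ embeds into $\R^4$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{prf}

Let $c<c_d$ and choose $c<c'<c_d$. By Theorem \ref{cycles} and Remark \ref{small}, the complex $Y_{c'}$ a.a.s.\ satisfies the hypotheses of Proposition \ref{embed}. Statement (1) follows from (\ref{couple}).

Let $c>c_d$ and choose $c_d<c_1<c$. By Lemma \ref{large}, a.a.s.\ the set $\cS$ of faces of $\Sh_{\F_2}(Y_{c_1})$ outside $Y_{c_1}$ has at least $\kappa\binom n{d+1}$ elements, for some fixed $\kappa>0$. By Chernoff's bound and $d\ge2$, a.a.s.\ each vertex lies in $O(n^{d-1})$ faces of $Y_{c_1}$. Condition on such a $Y_{c_1}$.

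The faces of $\cS$ arriving between times $c_1$ and $c$ are independent and uniform in $\cS$. Their number is Poisson with mean of order $n^d$, so a.a.s.\ it exceeds $m=\lceil n^{d-1/4}\rceil$. By Theorem \ref{sprinkle}, a.a.s.\ $Y_c$ has no almost embedding into $\R^{2d}$. Statement (2) follows from (\ref{couple}). \qed

\begin{proof}[Proof of Corollary \ref{global}]
Take $\delta$ from Theorem \ref{ALLMthm}. Add all ridges to a subcomplex with at most $\delta n^d$ faces. By Remark \ref{small}, a.a.s.\ every complex obtained in this way satisfies the hypotheses of Proposition \ref{embed}. The last assertion follows from statement (2) of Theorem \ref{main}, since $Y_d(n,c/n)$ a.a.s.\ has $O(n^d)$ faces.
\end{proof}

\end{document}
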